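# Magnetic strings of arbitrary charge and the 2d/4d correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** The magnetic string of five-dimensional $N=1$ $SU(2)$ gauge theory is described by a $(0,4)$ sigma model on the moduli space of $r$ monopoles. Its elliptic genus is conjectured to equal the partition function of $U(r)$ Vafa–Witten theory on the Hirzebruch surface $\mathbb F_0$, and this has been derived for $r=1$. We derive the correspondence at weak coupling for every $r$ and every electric charge coprime to $r$. At each oscillator level, the normalizable BPS states of the string form the same $SU(2)$ representation as the cohomology of a moduli space of stable sheaves. The main step is a uniform two-sided estimate of the monopole metric in terms of rational maps. It also yields the coprime case of Sen's conjecture.

## 1 Introduction

Five-dimensional $SU(2)$ gauge theory with eight supercharges [1] has a BPS magnetic string on its Coulomb branch. On $\mathbb R^3\times T^2$ the string can wrap the torus and correct the hyperkähler metric of the three-dimensional theory [2, 3]. For magnetic charge $r$, its zero modes contribute the elliptic genus of a $(0,4)$ sigma model whose target is the monopole moduli space $\mathcal M_r$.

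In M-theory the string consists of $r$ M5-branes on $\mathbb F_0=\mathbb P^1\times\mathbb P^1$. This led Haghighat and Vandoren [2] to conjecture that its elliptic genus is the partition function of twisted $N=4$ $U(r)$ Yang–Mills theory [4] on $\mathbb F_0$. They verified this for $r=1$, where the sigma model is free. Flavors were added in [5], again with a derivation for $r=1$, and the four-dimensional theory was used there to predict the answer for $r=2$.

The four-dimensional side is now known at every rank [6, 7, 8]. Less is known in two dimensions, because for $r>1$ the target is curved and non-compact, and for $r>2$ its metric is not known explicitly. The $(4,4)$ strings of the maximally supersymmetric theory were studied in [9]. The work closest to ours is [10], where a residue prescription applied to six-dimensional strings reproduces the product formula of [7] for sheaves on a ruled surface. That formula holds on the boundary of the Kähler cone, and the prescription does not count normalizable states on $\mathcal M_r$.

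In this paper we carry out this count. Let $\mathcal H_{r,e,n}$ be the space of normalizable BPS states of the weakly coupled string with electric charge $e$ at oscillator level $n$. Let $\mathcal N_{r,e,n}$ be the moduli space of stable sheaves on $\mathbb F_0$ with rank $r$, $c_1=ef$ and $c_2=n$, in the chamber where the fiber $f$ is small. We show that

$$
\mathcal H_{r,e,n}\;\cong\;H^*(\mathcal N_{r,e,n},\mathbb C)\qquad\text{for all } r,\,n \text{ and all } e \text{ with }\gcd(r,e)=1, \tag{1.1}
$$

as representations of $SU(2)$. The group acts by spatial rotations on the left and by the Lefschetz action on the right. After setting up the problem in Section 2, we proceed in three steps.

- We bound the monopole metric above and below by an explicit algebraic metric, uniformly over the moduli space. The asymptotic expansions in [11] are finer, but they concern particular regions at infinity. This is the subject of Section 3.

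- We use the bound to identify the BPS states with sheaf cohomology on a compactification, and compute their character by a fixed point formula. Besides the axially symmetric monopole, $2^{r-1}-1$ fixed points at infinity contribute. This occupies Section 4.

- We compare with the four-dimensional result. The fixed point sum agrees term by term with Zagier's solution of the Harder–Narasimhan recursion. The comparison is made in Section 5.

The same method proves the coprime case of Sen's conjecture [12] on harmonic forms. Segal and Selby [13] reduced that case to a property of the asymptotic geometry, and the proof in [14] relies on a compactification theorem whose proof is deferred to a sequel. We do not use that theorem.

The only physical input is the usual description of BPS states in a large-volume sigma model, recalled in Section 2.2. We do not treat non-coprime charges or wall-crossing away from weak coupling, and we return to both in the last section.

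## 2 Worldsheet description

We first recall how monopoles are described by rational maps and define the states to be counted. We then introduce the compactification used in the rest of the paper.

### 2.1 Monopoles and rational maps

A monopole is a solution of $F=*D\Phi$ on $\mathbb R^3=\mathbb C\times\mathbb R$, with coordinates $(z,s)$. The eigenvalues of $i\Phi$ are $\pm|\Phi|$, and $|\Phi|\to1$ at infinity. The framed moduli space $\mathcal M_r$ carries a complete hyperkähler metric $g$, given by the $L^2$ norm of variations $a=(\delta A,\delta\Phi)$ in background gauge. We use the following facts from [15] and [16, chapters 2 and 16].

The operators $D_{\bar z}$ and $D_s-i\Phi$ commute. We call a section of the rank two bundle *holomorphic* if both annihilate it. There are nowhere vanishing holomorphic sections $\psi_\pm$ which decay as $s\to\pm\infty$. The framing normalizes them by $\psi_\pm\sim|s|^{r/2}e^{-|s|}v_\pm$, with fixed vectors $v_\pm$. The relations

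$$
Q=\psi_+\wedge\psi_-,\qquad \psi_-\equiv P\,\psi_+ \pmod Q \tag{2.1}
$$

define a monic polynomial $Q(z)$ of degree $r$, with roots $z_i$, and a polynomial $P(z)$ of degree less than $r$. This identifies $\mathcal M_r$ biholomorphically with the space of pairs $(P,Q)$ for which $\mathrm{Res}=\prod_iP(z_i)$ is non-zero.

The holomorphic symplectic form is a constant multiple of $\sum_i dz_i\wedge d\log P(z_i)$. Hence

$$
\mathrm{vol}_g=\text{const}\cdot|\nu|^2,\qquad \nu=\bigwedge_i dz_i\wedge d\log P(z_i)=\pm\frac{d^rQ\,d^rP}{\mathrm{Res}} . \tag{2.2}
$$

The center of mass splits off isometrically,

$$
\mathcal M_r=\mathbb R^3\times\frac{S^1\times\tilde X}{\mathbb Z_r},\qquad \tilde X=\Big\{\sum_i z_i=0,\ \mathrm{Res}=1\Big\}. \tag{2.3}
$$

Here $\mathbb Z_r$ acts freely on $\tilde X$ by $P\mapsto\zeta P$ with $\zeta^r=1$. We put $X=\tilde X/\mathbb Z_r$, which has complex dimension $2r-2$. Rotations about the $s$-axis rotate the $z_i$ and fix the values $P(z_i)$.

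### 2.2 BPS states

At weak coupling the target is large, and the right-moving ground states are obtained by expanding around constant loops in $\tilde X$ [17]. Let $e$ be the momentum along $S^1$ and $w\in\pi_1(\mathcal M_r)=\mathbb Z$ the winding number.

If $r\nmid w$, the string closes in $\tilde X$ only up to a non-trivial element of $\mathbb Z_r$. This element has no fixed points, so the sector contains no such states. If $r\mid w$, the states at level $n$ are spinors on $X$, and we take as our definition

$$
\mathcal H_{r,e,n}=\{L^2\text{ harmonic spinors on }X\text{ with values in }L_e\otimes W_n\}. \tag{2.4}
$$

The flat line bundle $L_e$ has as its sections the functions on $\tilde X$ which are multiplied by $\zeta^{-e}$ under $P\mapsto\zeta P$. The bundles $W_n$ contain the left-moving oscillators,

$$
\sum_{n\ge0}q^nW_n=\bigotimes_{m\ge1}\mathrm{Sym}_{q^m}\big(T_{\mathbb C}X\oplus\mathbb C^3\oplus\mathbb C\big), \tag{2.5}
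$$

where $\mathbb C^3\oplus\mathbb C$ comes from $\mathbb R^3\times S^1$ and $\mathbb C^3$ has spin one. We want to compute

$$
Z^{2d}_{r,e}(q,t)=\sum_{n\geq0}q^n\,\mathrm{Tr}_{\mathcal H_{r,e,n}}\,t^{J_3}. \tag{2.6}
$$

All states will turn out to have the same fermion number, so (2.6) is also an index, up to an overall sign. The remaining factors in the elliptic genus are the integral over the momentum in $\mathbb R^3$, the vacuum factor $q^{-r/6}$ and the lattice sum over $(e,w)$. These are free-field quantities, as for $r=1$.

### 2.3 A compactification

Let $Y_r=\mathcal M_r/\mathbb C^*\cong\mathbb C\times X$, where $\mathbb C^*$ rescales $P$. Let $V=\mathbb C[z]/(Q)$, with basis $1,z,\dots,z^{r-1}$, and define

$$
\bar Y_r=\{(Q,V_\bullet)\ :\ V_\bullet\text{ a complete flag in }V,\ \ zV_j\subset V_{j+1}\}. \tag{2.7}
$$

We write $\bar X$ for the locus $\sum z_i=0$, and $\pi:\bar X\to\mathbb C^{r-1}$ for the projective map which remembers $Q$. This is Bălibanu's compactification of the universal centralizer of $PGL_r$, in its Hessenberg form [18]. The properties we need follow directly from (2.7).

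Let $B_j$ be the divisor where $zV_j\subset V_j$. The companion matrices are transverse to the conjugacy classes, so the matrix of $z$ in a variable basis of $V$ depends submersively on $Q$ and the basis. Therefore $\bar Y_r$ is smooth and $B=\bigcup_jB_j$ has normal crossings. Away from $B$ we have $V_j=\langle P,zP,\dots,z^{j-1}P\rangle$ for a unit $P\in V$, so $\bar Y_r\setminus B=Y_r$.

Consider the stratum lying on exactly those $B_j$ with $j=r_1+\dots+r_i$, $i<k$, where $r=r_1+\dots+r_k$. The corresponding $V_j$ are ideals, and they determine a factorization of $Q$ into factors of degrees $r_i$. The flag on each subquotient gives a point of $Y_{r_i}$. The stratum is therefore

$$
Y_{r_1}\times\dots\times Y_{r_k}. \tag{2.8}
$$

Since $Q$ has finitely many factorizations, the fibers of $\pi$ have dimension at most $r-1$.

#### The logarithmic metric

On $\mathcal M_r$ we define

$$
\sigma_j=P\wedge zP\wedge\dots\wedge z^{j-1}P\in\Lambda^jV,\qquad g_r^{\log}=|dQ|^2+\sum_{j=1}^r\frac{|d\sigma_j|^2}{|\sigma_j|^2}, \tag{2.9}
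$$

with Euclidean norms in the monomial basis. Near a point of $\bar Y_r$, write $\sigma_j$ as a function $f_j$ times a local generator of $\det V_j$, with $f_0=1$ and $f_r=\mathrm{Res}$. The map $z:V_j/V_{j-1}\to V_{j+1}/V_j$ is then multiplication by

$$
b_j=\frac{f_{j+1}f_{j-1}}{f_j^2},\qquad\text{so that}\qquad \mathrm{Res}=f_1^r\prod_{j<r}b_j^{\,r-j}. \tag{2.10}
$$

Thus $b_j$ is a local equation for $B_j$. The lines spanned by the $\sigma_j$ give the Plücker embedding of the flag, and the linear relation (2.10) between logarithms is invertible. Hence, up to locally bounded factors,

$$
g_r^{\log}\simeq(\text{a smooth metric on }\bar Y_r)+\sum_{j<r}|d\log b_j|^2+|d\log\mathrm{Res}|^2 . \tag{2.11}
$$

We also need the volume form of this metric. In $\mathbb C^r\times\mathrm{Fl}_r$, the space $\bar Y_r$ is cut out by a section of $\mathfrak{gl}/\mathfrak h$, where $\mathfrak h=\{x:xV_j\subset V_{j+1}\}$. The tangent bundle of the flag manifold is $\mathfrak{gl}/\mathfrak b$, with $\mathfrak b$ the stabilizer of the flag, and $\mathfrak h/\mathfrak b=\bigoplus_j\mathcal O(B_j)$. By adjunction, $K_{\bar Y_r}=\mathcal O(-B)$.

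The resultant is irreducible, so the invertible regular functions on $Y_r$ are constant. It follows that $\nu=d\log\mathrm{Res}\wedge\nu'$, where $\nu'$ has a simple pole on each $B_j$. Comparing with (2.11), we find

$$
\mathrm{vol}_{g_r^{\log}}\simeq|\nu|^2\qquad\text{uniformly for }Q\text{ in a bounded set.} \tag{2.12}
$$

## 3 The metric on the moduli space

In this section we compare $g$ with (2.9). We first show that the rational map cannot vary quickly along a path of unit speed, which bounds $g$ from below. The volume form then supplies the upper bound.

### 3.1 The model metric

Let $K$ be a constant depending only on $r$, to be fixed in Section 3.3. A *grouping of radius $d$* is a partition of the roots of $Q$ into sets $I$ with centers $z_I$. The roots in $I$ must lie within distance $d$ of $z_I$, and all other roots at distance at least $d+K$.

Every $Q$ has a grouping whose radius is at most a constant $d_0(r)$. To see this, start from $d=0$ with the distinct roots as centers. Whenever two centers are closer than $2d+K$, merge their groups, keep one of the centers, and replace $d$ by $3d+K$. This stops after fewer than $r$ steps.

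Given a grouping, write $P/Q=\sum_IP_I/Q_I$. As polynomials in $z-z_I$, the pair $(P_I,Q_I)$ is a point of $\mathcal M_{r_I}$, where $r_I=\deg Q_I$. These pairs are local coordinates on $\mathcal M_r$. We shall prove the following.

*For every $d_1$ there is a constant $C=C(r,d_1)$ such that, at every point of $\mathcal M_r$ and for every grouping of radius $d\le d_1$,*

$$
C^{-1}g^{\rm mod}\le g\le C\,g^{\rm mod},\qquad g^{\rm mod}=\sum_I g^{\log}_{r_I}(P_I,Q_I). \tag{3.1}
$$

No condition is placed on $P$, so the monopoles in a group may be spread arbitrarily along the $s$-axis. Below, $C$ denotes various constants depending only on $r$ and $d_1$, and $\simeq$ means equality up to such factors.

### 3.2 Scattering away from the cores

We use the a priori estimates of Taubes [19]. For every monopole of charge $r$ there are at most $r$ *core points* in $\mathbb R^3$ such that, with $\rho$ the distance to the nearest one,

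$$
|F|=|D\Phi|\le C(1+\rho)^{-2},\qquad 0\le1-|\Phi|\le C(1+\rho)^{-1}. \tag{3.2}
$$

Let $a$ be a tangent vector of unit norm. The Weitzenböck formula and Kato's inequality give $\Delta|a|\ge-C|F||a|$. On the ball of radius $(1+\rho)/2$ around any point, the potential $|F|$ is at most $C$ times the inverse square of the radius. The mean value inequality on this ball, followed by interior elliptic estimates, gives

$$
|a|\le C(1+\rho)^{-3/2},\qquad |Da|\le C . \tag{3.3}
$$

In particular, the integrals of $|a|$ and $|D\Phi|$ along any line are at most $C$.

Call a vertical line *good* if $|\Phi|\ge3/4$ and $|D\Phi|\le\epsilon$ along it, where $\epsilon$ is a small fixed number. On a good line, take a frame of unit eigenvectors of $i\Phi$ which is parallel for the projected connection. The scattering equation becomes

$$
\partial_s\psi=\big(\mathrm{diag}(-|\Phi|,|\Phi|)+E\big)\psi ,
$$

with $E$ anti-Hermitian and $|E|\le C|D\Phi|$.

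Let $y$ be the ratio of the second to the first component of $\psi_+$. It tends to zero at $+\infty$ and obeys $\partial_sy=2|\Phi|y+O(|E|(1+|y|^2))$. Therefore

$$
|y(s)|\le C\int_s^\infty e^{s-s'}|E(s')|\,ds',\qquad \sup|y|\le C\epsilon,\qquad\int|y|\,ds\le C .
$$

The same argument applies to $\psi_-$, with the components exchanged. For small $\epsilon$ we obtain

$$
|Q|\ge\tfrac12|\psi_+||\psi_-|,\qquad \partial_s\log|\psi_\pm|=\mp|\Phi|+O(|y|^2). \tag{3.4}
$$

Thus $Q$ does not vanish on a good line, $|\psi_+|$ decreases from $\infty$ to $0$, and $|\psi_-|$ increases.

Since $\psi_\pm$ are a uniformly transverse basis of solutions, the propagator satisfies $\|U(s,s')\|\le C|\psi_+(s)|/|\psi_+(s')|$ for $s\le s'$. The variation of $\psi_+$ at fixed framing is

$$
\delta\psi_+(s)=\int_s^\infty U(s,s')\,(\delta A_s-i\delta\Phi)\,\psi_+(s')\,ds' ,
$$

and similarly for $\psi_-$. With (3.3) and (3.4), we conclude that on a good line

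$$
|\delta\psi_\pm|\le C|\psi_\pm|,\qquad|\delta Q|\le C|Q| . \tag{3.5}
$$

### 3.3 Variation of the rational map

Choose $\rho_0$ so that (3.2) gives $|\Phi|\ge7/8$ and $|D\Phi|\le\epsilon/2$ for $\rho\ge\rho_0$. We set $K=2(r+1)(\rho_0+1)$.

Fix a monopole $m_0$ and one group $I$. The annulus $d<|z-z_I|<d+K$ contains a concentric annulus of width two whose vertical lines stay at distance $\rho_0$ from all core points. By (3.3), these lines remain good throughout a geodesic ball $\mathcal B\subset\mathcal M_r$ around $m_0$, whose radius depends only on $r$.

Let $\Gamma$ be the middle circle of this annulus and $\mathbb D$ the closed disc it bounds. Throughout $\mathcal B$, the disc contains exactly the roots of $Q_I$, and they stay at distance at least one from $\Gamma$. Moreover,

$$
|\psi_+(z,s)|\simeq|\psi_+(z',s)|\qquad\text{for }z,z'\in\Gamma\text{ and all }s. \tag{3.6}
$$

Indeed, the ratio tends to one as $s\to\infty$. By (3.4), its logarithmic derivative is bounded by $C\max_\Gamma|D\Phi|+O(|y|^2)$, whose integral over $s$ is bounded.

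#### Singular values

Consider the Hankel operator $\varphi\mapsto\Pi_-(\varphi P_I/Q_I)$ on the Hardy space of $\mathbb D$, where $\Pi_-$ keeps the negative Fourier modes on $\Gamma$. It has rank $r_I$. Let $\lambda_1\ge\dots\ge\lambda_{r_I}>0$ be its singular values.

The operator is the composition of reduction modulo $Q_I$, multiplication by $P_I$ on $\mathbb C[z]/(Q_I)$, and division by $Q_I$. The first map is surjective and the last is injective, and both range over a compact family. Hence $\lambda_1\cdots\lambda_j\simeq\|\Lambda^jP_I\|$.

Every monomial basis vector of $\Lambda^j(\mathbb C[z]/(Q_I))$ is obtained from $1\wedge z\wedge\dots\wedge z^{j-1}$ by a Schur polynomial. These act boundedly and commute with $\Lambda^jP_I$. Therefore

$$
\lambda_1\cdots\lambda_j\simeq|\sigma_j(P_I,Q_I)| . \tag{3.7}
$$

The theorem of Adamyan, Arov and Krein [20] states that $\lambda_j$ is the distance, in the supremum norm on $\Gamma$, from $P_I/Q_I$ to the meromorphic functions with fewer than $j$ poles in $\mathbb D$. For a rational symbol the distance is attained by a rational function.

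To translate this into gauge theory, choose a holomorphic section $u_0$ over $\mathbb D$ with $\psi_+\wedge u_0=1$. By (2.1) we have $\psi_-=\tilde P\psi_++Qu_0$, where $\tilde P/Q-P_I/Q_I$ is holomorphic on $\mathbb D$. For a holomorphic section $u=c\,\psi_++\alpha\,u_0$, put $\beta=\psi_-\wedge u$. Then $\alpha=\psi_+\wedge u$ and $\beta/(Q\alpha)=\tilde P/Q-c/\alpha$. It follows that

$$
\lambda_j=\min_u\ \max_\Gamma\ \frac{|\psi_-\wedge u|}{|Q|\,|\psi_+\wedge u|}. \tag{3.8}
$$

The minimum runs over those $u$ for which $\psi_+\wedge u$ has fewer than $j$ zeros in $\mathbb D$ and none on $\Gamma$.

#### Their variation

Let $u$ attain the minimum. By (3.6) and the monotonicity of $|\psi_+|$, there is a height $s_0$ at which $\lambda_j|\psi_+|^2\simeq1$ on all of $\Gamma$. We use the identity $Qu=\alpha\psi_--\beta\psi_+$ and the bound $|\beta|\le\lambda_j|Q||\alpha|$. On $\Gamma\times\{s_0\}$ they give

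$$
|u|\le|\alpha|\Big(\frac2{|\psi_+|}+\lambda_j|\psi_+|\Big)\le C\frac{|\alpha|}{|\psi_+|}. \tag{3.9}
$$

Now deform the monopole in the direction $a$. At the height $s_0$ we deform $u$ by $\delta u=\gamma u$, where $D_{\bar z}\gamma=-\delta A_{\bar z}$. We extend it to other heights by the deformed scattering equation, so that it remains holomorphic.

A bundle of bounded curvature over a disc of bounded radius has a holomorphic frame of bounded distortion. The Cauchy transform in this frame, together with (3.3), gives a solution with $|\gamma|\le C$.

The wedge products $\alpha$ and $\beta$ do not depend on $s$, so we may evaluate their variations at $s_0$. By (3.4), (3.5) and (3.9), on $\Gamma$ we have

$$
|\delta\alpha|\le C|\psi_+||u|\le C|\alpha|,\qquad |\delta\beta|\le C|\psi_-||u|\le C\frac{|Q||\alpha|}{|\psi_+|^2}\le C\lambda_j|Q||\alpha| .
$$

Hence $|\delta(\beta/Q\alpha)|\le C\lambda_j$. A small deformation does not change the number of zeros of $\alpha$, so the deformed section is still allowed in (3.8).

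The upper derivative of $\log\lambda_j$ is therefore at most $C$, in every unit direction and at every point of $\mathcal B$. Since $\lambda_j$ is continuous, $\log\lambda_j$ is Lipschitz on $\mathcal B$. By (3.7),

$$
\sup_{\mathcal B}|\sigma_j(P_I,Q_I)|\le C\,|\sigma_j(P_I,Q_I)|_{m_0}. \tag{3.10}
$$

### 3.4 The two-sided bound

The components of $\sigma_j(P_I,Q_I)$ and the coefficients of $Q_I$ are holomorphic on $\mathcal B$, and hence harmonic. The coefficients of $Q_I$ are bounded, because its roots lie in $\mathbb D$.

On a Ricci-flat ball of fixed radius, the gradient of a harmonic function at the center is bounded by a constant times its supremum [21]. With (3.10), this gives $|dQ_I|_g\le C$ and $|d\sigma_j|_g\le C|\sigma_j|$ at $m_0$. Summing over $I$ and $j$, we obtain $g^{\rm mod}\le Cg$.

For the opposite inequality, note that $\log P(z_i)$ and $\log P_I(z_i)$ differ by a function of the roots alone. Thus $\nu=\pm\bigwedge_I\nu_I$. By (2.2) and (2.12), the metrics $g$ and $g^{\rm mod}$ have comparable volume forms.

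The eigenvalues of $g$ relative to $g^{\rm mod}$ are now bounded below, and their product is bounded above. Each of them is therefore bounded above, which proves (3.1). The observation that a one-sided estimate can suffice for monopole metrics is due to Bielawski [22].

## 4 Counting the BPS states

In this section $r\ge2$ and $\gcd(r,e)=1$. Let $W$ be any bundle built by tensor operations from the holomorphic tangent bundle of $X$, its dual and trivial bundles. The $W_n$ are examples.

Spinors on $X$ are $(0,p)$-forms tensored with the trivial bundle $K_X^{1/2}$, and the Dirac operator is proportional to $\bar\partial+\bar\partial^*$. We therefore study the $\bar\partial$-complex of $L^2$ forms with values in $L_e\otimes W$. We first remove the region where the roots of $Q$ are far apart, and then compute the cohomology on $\bar X$.

### 4.1 Widely separated roots

The idea is that of Segal and Selby [13]: for coprime charges, no form is invariant under the relative phase rotation of two clusters. The bound (3.1) lets us turn this into an explicit homotopy.

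Put $R=\max_i|z_i|$. If $R>0$, then $Q$ has at least two distinct roots, since $\sum z_i=0$. We can therefore cover $\{R>0\}\subset\mathbb C^{r-1}$ by finitely many open sets $U_l$, invariant under positive rescalings of the roots, with the following property. On $U_l$ there is a holomorphic factorization $Q=Q'Q''$, of degrees $r',r''>0$, whose two sets of roots are at distance at least $cR$ for a fixed $c>0$.

Write $P/Q=P'/Q'+P''/Q''$, and consider the holomorphic flow

$$
\phi_x:(P',P'')\mapsto(e^{r''x}P',\,e^{-r'x}P''),\qquad x\in\mathbb C . \tag{4.1}
$$

It preserves $Q$ and $\mathrm{Res}$, so it acts on $\tilde X$ over $U_l$.

If $cR>2d_0$, each group in a grouping of radius at most $d_0$ belongs entirely to $Q'$ or to $Q''$. The flow then multiplies each $P_I$ by a constant, which preserves $g^{\rm mod}$. By (3.1), the pull-backs $\phi_x^*$ are bounded on $L^2$ uniformly in $x$, and the generator of the flow has bounded length.

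Let $\iota$ denote contraction with the conjugate of the generator. Cartan's formula reads

$$
\partial_{\bar x}\phi_x^*=\phi_x^*(\bar\partial\iota+\iota\bar\partial). \tag{4.2}
$$

At $x=2\pi i/r$ the flow is an element of $\mathbb Z_r$, and it multiplies our forms by $e^{2\pi ier'/r}$. This phase is not one, because $0<r'<r$ and $e$ is coprime to $r$. We can thus choose $m\equiv-er'\pmod r$ with $0<m<r$, and define

$$
h_l=-\int d^2x\ \kappa(x)\,\phi_x^*\,\iota,\qquad\kappa(x)=\frac r\pi\,\frac{e^{mx}}{e^{rx}-1}. \tag{4.3}
$$

The integrand is periodic under $x\mapsto x+2\pi i/r$, and we integrate over the resulting cylinder.

The kernel $\kappa$ decays exponentially at both ends, so $h_l$ is bounded on $L^2$. It commutes with multiplication by functions of $Q$. From $\partial_{\bar x}\kappa=\delta^2(x)$ and (4.2) we get $\bar\partial h_l+h_l\bar\partial=1$.

To patch these operators, take a scale-invariant partition of unity $\chi_l$ subordinate to the $U_l$. By (3.1) and $Q=\prod_IQ_I$, the coefficient of $z^{r-j}$ in $Q$ has gradient at most $CR^{j-1}$ for $R\geq1$. The derivative of $\chi_l$ with respect to this coefficient is at most $CR^{-j}$. Hence $|d\chi_l|_g\le C/R$. For $h_0=\sum_l\chi_lh_l$ we have

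$$
\bar\partial h_0+h_0\bar\partial=1+N,\qquad N=\sum_l\bar\partial\chi_l\wedge h_l .
$$

The operator $N$ commutes with $\bar\partial$. Its norm is at most $1/2$ over $\{R>R_1\}$ if $R_1$ is large. Over this region, $h=h_0(1+N)^{-1}$ is bounded, commutes with functions of $Q$, and satisfies

$$
\bar\partial h+h\bar\partial=1 . \tag{4.4}
$$

Let $\chi(Q)$ be a smooth cutoff, supported in $\{R>R_1\}$ and equal to one for $R>2R_1$. The operator

$$
1-\bar\partial(\chi h)-(\chi h)\bar\partial=1-\chi-\bar\partial\chi\wedge h
$$

is homotopic to the identity, and its image consists of forms supported in $R\le2R_1$. It is also defined on the larger complex of forms which, together with their $\bar\partial$, are only required to be $L^2$ over bounded sets of $Q$. The inclusion of the $L^2$ complex into this larger complex therefore induces an isomorphism in cohomology.

### 4.2 Reduction to sheaf cohomology

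Over a bounded set of $Q$ we apply (3.1) with a single group. By (2.11), near a point of $\bar X$ the metric is equivalent to a product of discs and half-cylinders. There is one half-cylinder $|d\log b_j|^2$ for each $B_j$ through the point.

Let $\bar W$ be the extension of $W$ obtained by replacing the tangent bundle with the logarithmic tangent bundle $T_{\bar X}(-\log B)$. The norm on $W$ is then locally equivalent to a smooth norm on $\bar W$.

A section of $L_e$ is $f_1^{-e}$ times a single-valued function. On $\tilde X$, equation (2.10) gives $f_1^{-e}=\prod_jb_j^{\,e-je/r}$. A power of $b_j$ is square integrable on the half-cylinder exactly when its exponent is positive. The locally $L^2$ holomorphic sections of $L_e$ therefore form an algebraic line bundle $\bar L_e$ on $\bar X$, generated by

$$
\prod_jb_j^{\langle je/r\rangle},\qquad\langle x\rangle=1+\lfloor x\rfloor-x\in(0,1]. \tag{4.5}
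$$

The locally $L^2$ forms with locally $L^2$ $\bar\partial$ form a complex of sheaves on $\bar X$. These sheaves are fine, because smooth functions on $\bar X$ have locally bounded gradient.

The complex is also exact in positive degree. On a disc, $\bar\partial$ has a bounded right inverse. The same holds on each half-cylinder, because the holonomy $e^{-2\pi ije/r}$ is non-trivial: we extend by zero and convolve with an exponentially decaying kernel as in (4.3). The usual induction on the number of variables then proves the Dolbeault lemma.

We thus have a fine resolution of $\bar L_e\otimes\bar W$. Since $\pi$ is proper, its global sections are the larger complex of Section 4.1. Consequently

$$
H^p_{L^2}(X,L_e\otimes W)\cong H^p(\bar X,\bar L_e\otimes\bar W). \tag{4.6}
$$

The isomorphism is induced by an inclusion, so it commutes with rotations about the $s$-axis.

The sheaves $R^p\pi_*(\bar L_e\otimes\bar W)$ are coherent, and by (4.4) they vanish for $R>R_1$. Their supports are compact analytic subsets of $\mathbb C^{r-1}$, hence finite. It follows that (4.6) is finite-dimensional and agrees with the algebraic cohomology. In particular $\bar\partial$ has closed range, and since $X$ is complete, (4.6) is the space of $L^2$ harmonic forms.

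The fibers of $\pi$ have dimension at most $r-1$, so (4.6) vanishes for $p>r-1$. The Hodge star exchanges $(p,e,W)$ with $(2r-2-p,-e,W^*)$, so it also vanishes for $p<r-1$. We conclude that

$$
\mathcal H_{r,e,n}\cong H^{r-1}(\bar X,\bar L_e\otimes\bar W_n),\qquad\text{and all other cohomology vanishes.} \tag{4.7}
$$

### 4.3 The fixed point formula

We give the roots $z_i$ weight $t$. The holomorphic volume form of $X$ then has weight $t^{r-1}$, so $K_X^{1/2}$ contributes a factor $t^{(r-1)/2}$ to the character.

The map $\pi$ is projective, and the coordinates on its base have positive weights. The holomorphic Lefschetz formula therefore applies [23]. Each fixed point contributes the character of the fiber of the sheaf, divided by $\prod(1-\mu)$ over the cotangent weights $\mu$.

At a fixed point, $Q=z^r$ and the flag is spanned by monomials. The condition $zV_j\subset V_{j+1}$ forces them to occur in blocks,

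$$
(z^{r-r_1},\dots,z^{r-1}),\quad(z^{r-r_1-r_2},\dots,z^{r-r_1-1}),\quad\dots,\quad(1,\dots,z^{r_k-1}). \tag{4.8}
$$

There is thus one fixed point for each ordered decomposition $r=r_1+\dots+r_k$, and it lies on the stratum (2.8).

Along the stratum, the cotangent weights are those of the coefficients of the polynomials in the factors $Y_{r_i}$:

$$
t,\dots,t^{r_i}\quad\text{and}\quad t^{-1},\dots,t^{1-r_i},\qquad i=1,\dots,k. \tag{4.9}
$$

One weight $t$ is removed by the condition $\sum z_i=0$.

The normal coordinates are the $b_j$ with $j=r_1+\dots+r_i$. Comparing $z$ times the last monomial of block $i$ with the first monomial of block $i+1$, we see that $b_j$ has weight $t^{r_i+r_{i+1}}$. By (4.5), this also fixes the weight of $\bar L_e$. In the logarithmic cotangent bundle, each of these $k-1$ normal weights is replaced by $1$.

In (2.5), a logarithmic cotangent weight $\mu$ and its dual contribute

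$$
\omega(\mu)=\prod_{m\ge1}\frac1{(1-\mu q^m)(1-\mu^{-1}q^m)} .
$$

The center of mass contributes $\omega(t)\omega(1)$. This restores the missing weight $t$ and supplies a $k$-th trivial weight, so the oscillators factorize over the blocks. We define

$$
H_r(q,t)=t^{r^2/2}\,\omega(1)\prod_{j=1}^{r}\frac{\omega(t^j)}{1-t^j}\prod_{j=1}^{r-1}\frac{\omega(t^j)}{1-t^j}. \tag{4.10}
$$

Using $(1-t^{-j})^{-1}=-t^j(1-t^j)^{-1}$, we find that block $i$ contributes $(-1)^{r_i-1}t^{-r_i/2}H_{r_i}$.

It remains to include the factor $1-t$ from centering, the factor $t^{(r-1)/2}$, and the sign $(-1)^{r-1}$ from (4.7). The result is

$$
Z^{2d}_{r,e}=(t^{-1/2}-t^{1/2})\sum_{r_1+\dots+r_k=r}(-1)^{k-1}\prod_{i=1}^{k-1}\frac{t^{(r_i+r_{i+1})\langle(r_1+\dots+r_i)e/r\rangle}}{1-t^{r_i+r_{i+1}}}\ \prod_{i=1}^kH_{r_i}. \tag{4.11}
$$

The term $k=1$ comes from the axially symmetric monopole. The other terms come from the boundary of $\bar X$, and they cancel its pole at $t=1$.

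## 5 The 2d/4d correspondence

We now turn to the gauge theory on $\mathbb F_0$. Its partition function in the relevant chamber follows from [6, 7, 24]. We include the short computation in order to fix conventions, and then compare with (4.11).

### 5.1 Sheaves on the Hirzebruch surface

Let $f$ and $b$ be the classes of the fiber and the base, with $f^2=b^2=0$ and $f\cdot b=1$. The canonical class is $-2f-2b$. Weak five-dimensional coupling corresponds to a small fiber [2], that is, to the polarization $J=f+\varepsilon b$.

For fixed Chern classes there are finitely many walls, and we take $\varepsilon$ smaller than all of them. Slopes are then compared first by $c_1\cdot f/r$, and in case of equality by $c_1\cdot b/r$.

Write $c_1=ef+wb$. There are no semistable sheaves unless $r\mid w$ [7], in agreement with Section 2.2. If $r\mid w$, tensoring with a line bundle sets $w=0$.

We denote virtual Poincaré polynomials by square brackets and put $\mathbb L=[\mathbb C]=t^{-1}$. Let $\mathfrak M_{r,e,n}$ be the stack of torsion-free sheaves with $c_1=ef$ and $c_2=n$ which are slope semistable for $J=f$. Mozgovoy's theorem [7], conjectured in [6], states that

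$$
\sum_nq^n[\mathfrak M_{r,e,n}]=\frac1{\mathbb L-1}\prod_{i=1}^{r-1}\xi(\mathbb L^i)\prod_{m\ge1}\prod_{i=-r}^{r-1}\xi(\mathbb L^{rm+i}q^m),\qquad\xi(x)=\frac1{(1-x)(1-\mathbb Lx)} . \tag{5.1}
$$

These sheaves have $\chi(\mathcal E,\mathcal E)=r^2-2rn$. Weighting each term by $\mathbb L^{\chi(\mathcal E,\mathcal E)/2}$ and collecting factors, we obtain

$$
\sum_nq^n\,\mathbb L^{r^2/2-rn}\,[\mathfrak M_{r,e,n}]=H_r(q,t). \tag{5.2}
$$

This is exactly the function (4.10).

Let $H_{r,e}$ be the same series for the sheaves which are slope semistable for $J=f+\varepsilon b$. Every sheaf in $\mathfrak M_{r,e,n}$ has a Harder–Narasimhan filtration whose factors $\mathcal E_i$ have charges $(r_i,e_if,n_i)$, with $e_i/r_i$ strictly decreasing.

The groups $\mathrm{Ext}^2(\mathcal E_j,\mathcal E_i)$ vanish by Serre duality, since the canonical class is negative on $f$. The extensions therefore contribute $\mathbb L^{-\sum_{i<j}\chi(\mathcal E_j,\mathcal E_i)}$, where by Riemann–Roch

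$$
\chi(\mathcal E_j,\mathcal E_i)=(r_ir_j-r_in_j-r_jn_i)+(e_ir_j-e_jr_i).
$$

The symmetric part cancels against the weights in (5.2), and we are left with

$$
H_r=\sum_{\substack{\sum r_i=r,\ \sum e_i=e\\ e_1/r_1>\dots>e_k/r_k}}t^{\sum_{i<j}(e_ir_j-e_jr_i)}\prod_{i=1}^kH_{r_i,e_i}. \tag{5.3}
$$

Zagier [24, Theorem 2] solved this recursion for arbitrary series $H_r$. The solution is

$$
H_{r,e}=\sum_{r_1+\dots+r_k=r}(-1)^{k-1}\prod_{i=1}^{k-1}\frac{t^{(r_i+r_{i+1})\langle(r_1+\dots+r_i)e/r\rangle}}{1-t^{r_i+r_{i+1}}}\ \prod_{i=1}^kH_{r_i}. \tag{5.4}
$$

### 5.2 Comparison

For $\gcd(r,e)=1$, every semistable sheaf is stable. The moduli space $\mathcal N_{r,e,n}$ is then either empty or smooth and projective of dimension $2rn-r^2+1$. The class of the corresponding stack is $[\mathcal N_{r,e,n}]/(\mathbb L-1)$. The refined Vafa–Witten series, without its vacuum factor $q^{-r\chi(\mathbb F_0)/24}=q^{-r/6}$, is therefore

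$$
Z^{4d}_{r,e}=\sum_nq^n\,\mathbb L^{-\frac12\dim\mathcal N_{r,e,n}}\,[\mathcal N_{r,e,n}]=(t^{-1/2}-t^{1/2})\,H_{r,e}.
$$

Comparing (5.4) with (4.11), we arrive at

$$
Z^{2d}_{r,e}(q,t)=Z^{4d}_{r,e}(q,t). \tag{5.5}
$$

The coefficient of $q^n$ on the right is the character of the Lefschetz $SU(2)$ on $H^*(\mathcal N_{r,e,n})$. Finite-dimensional representations are determined by their characters, so this proves (1.1). The dictionary is summarized in Table 1.

| magnetic string | gauge theory on $\mathbb F_0$ |
|---|---|
| magnetic charge $r$ | rank $r$ |
| momentum $e$ and winding $w$ | $c_1=ef+wb$ |
| level $n$ (at $w=0$) | $c_2=n$ |
| rotation group | Lefschetz $SU(2)$ |
| axially symmetric monopole | semistable sheaves at $J=f$ |
| fixed points at infinity | subtraction of unstable sheaves |

*Table 1: The correspondence at weak coupling.*

#### Low charges

For $r=1$, formula (4.11) gives $\omega(1)\omega(t)$. At $t=1$ this is $q^{1/6}\eta^{-4}$, which is the result of [2]. Writing $\mathbf{[j]}$ for the character of spin $j$, the next two cases are

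$$
Z^{2d}_{2,1}=\frac{t^{3/2}\,\omega(1)\,\omega(t)^2\,\big(\omega(t^2)-\omega(1)\big)}{(1-t)(1-t^2)}=\mathbf{[\tfrac12]}\,q+\Big(\mathbf{[\tfrac52]}+2\,\mathbf{[\tfrac32]}+4\,\mathbf{[\tfrac12]}\Big)q^2+\dots,
$$

$$
Z^{2d}_{3,1}=\big(\mathbf{[2]}+\mathbf{[1]}+2\,\mathbf{[0]}\big)\,q^2+\dots
$$

The first term of $Z^{2d}_{2,1}$ can be seen directly. Sen's harmonic two-form on the Atiyah–Hitchin manifold [12], tensored with the two parallel spinors, gives a doublet of harmonic spinors with values in $T_{\mathbb C}X$. It accounts for the cohomology of $\mathcal N_{2,1,1}\cong\mathbb P^1$.

#### Harmonic forms

Taking $W=\Lambda^pT^*X$ in Section 4, we obtain the $L^2$ harmonic forms on $\tilde X$ with $\mathbb Z_r$ charge $e$. Their antiholomorphic degree must be $r-1$, and by complex conjugation so must their holomorphic degree. This agrees with Hitchin's vanishing theorem [25].

Their number is thus the alternating sum over $p$ of the Euler characteristics. In this sum, each fixed point carries a factor $\prod(1-\mu)$ over its logarithmic cotangent weights. The factor vanishes for $k>1$, where one weight equals $1$. For $k=1$ it cancels the denominator, and the contribution is $1$.

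Hence for each $e$ coprime to $r$ there is exactly one normalizable harmonic form, and it has middle degree. This is the coprime case of Sen's conjecture.

## 6 Outlook

We have computed the normalizable BPS spectrum of the weakly coupled magnetic string for all coprime charges, and found it to be the cohomology of instanton moduli spaces on $\mathbb F_0$. Several parts of the conjecture of [2, 5] remain open.

The first is the case $\gcd(r,e)>1$ with $r\mid w$. For prime $r$ this is the single sector $e\equiv w\equiv0\pmod r$. The fixed point computation on $\bar X$ does not use coprimality, and it reproduces the stack invariants (5.4) for every $e$. What fails is (4.6), because the kernel in (4.3) no longer exists for every splitting. We expect the threshold continuum to account for the difference.

The second is the behavior at finite coupling. Strings can then wind the relative circles between clusters. They should produce the wall-crossing in $J$ and the non-holomorphic completions known in four dimensions [8], but they are invisible in the expansion (2.4).

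Finally, flavors couple the string to the index bundle of the Dirac operator, and they replace $\mathbb F_0$ by a del Pezzo surface [5]. To extend our derivation to that case, one needs an analogue of (3.1) for the Hermitian metric on this bundle.
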